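\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}

\title[The slowest decay]{The slowest decay for the cubic wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study forward-global finite-energy solutions of
\[ (-\partial_t^2+\Delta_x)u+u^3=0,\qquad x\in\R^3, \]
with no hypothesis of symmetry, smallness or boundedness. We prove that all of them disperse. On compact sets they are $o(t^{-1/4})$, outside a set of times of density zero. The exponent $\frac14$ is sharp: for every $\sigma\in(\frac14,1)$ we construct smooth global solutions of arbitrarily small energy with
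\[ t^{\sigma}u(t,t^\sigma y)\to U(|y|)\qquad (t\to\infty), \]
where $U$ is the Lane--Emden function. They decay more slowly than the self-similar solution $\sqrt2/t$, and for $\sigma\le\frac12$ their rate is impossible for free waves of finite energy. The results hold for every power $1<p<5$, with $\frac1{p+1}$ in place of $\frac14$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the focusing wave equation
\begin{equation}\label{eq:main}
(-\partial_t^2+\Delta_x)u+|u|^{p-1}u=0,\qquad x\in\R^3,
\end{equation}
for real-valued $u$ and $1<p<5$. The main example is $p=3$. The conserved energy
\[ E=\int_{\R^3}\Big(\tfrac12|\partial u|^2-\tfrac1{p+1}|u|^{p+1}\Big)dx,\qquad \partial u=(\partial_tu,\nabla u), \]
is indefinite, and many solutions blow up \cite{Lev74}. Between blowup and scattering the cubic equation has global solutions that decay like $\sqrt2/t$. They were observed numerically by Bizo\'n and Zengino\u{g}lu \cite{BizZen09}. Donninger and Zengino\u{g}lu \cite{DonZen14} constructed a manifold of hyperboloidal data with this nondispersive behavior, see also \cite{BurDon17}. Duyckaerts and Negro \cite{DuyNeg} found examples with Cauchy data of finite energy.

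These works describe particular global solutions, and they leave two basic questions open. Does every global solution of finite energy decay? If so, how slow can the decay be? There are two obvious candidates for the limiting rate, the self-similar rate $t^{-1}$ and the rate $t^{-1/2}$ suggested by free waves of finite energy. We show that decay always takes place and that the limiting rate is $t^{-1/4}$.

By a \emph{solution} on a time interval $I$ we mean a distributional solution in the usual local well-posedness class
\[ C(I,H^1_{\rm loc}(\R^3))\cap C^1(I,L^2_{\rm loc}(\R^3))\cap L^5_{\rm loc}(I,L^{10}_{\rm loc}(\R^3)). \]
We set
\[ e:=|\partial u|^2+|u|^{p+1},\qquad \mc E(t):=\int_{\R^3}e(t,x)\,dx,\qquad \kappa:=\frac{5-p}{p+3}\in(0,1). \]
A \emph{global finite-energy solution} is a solution on $[0,\infty)$ with $\mc E(0)<\infty$.

\begin{theorem}\label{thm:decay}
Let $1<p<5$ and let $u$ be a global finite-energy solution of Eq.~\eqref{eq:main}. Then $\sup_{t\ge0}\mc E(t)\le C_p\,\mc E(0)$, and the following holds.
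\begin{enumerate}
\item[(i)] For every $\nu\in(p+1,6)$ and $\delta>0$,
\[ \lim_{t\to\infty}\|u(t)\|_{L^\nu(\R^3)}=0,\qquad
\lim_{t\to\infty}\int_{||x|-t|\ge\delta t}e(t,x)\,dx=0, \]
and
\[ \lim_{T\to\infty}\frac1T\int_0^T\!\!\int_{\R^3}\Big(|u|^{p+1}+\big|\nabla u+\tfrac{x}{|x|}\partial_tu\big|^2\Big)dx\,dt=0. \]
\item[(ii)] For all $R,T>0$, $t_0\ge0$ and $x_0\in\R^3$,
\[ \frac1T\int_{t_0}^{t_0+T}\!\!\int_{|x-x_0|<R}e\,dx\,dt\le C_p\Big(\frac RT\Big)^{\kappa}\mc E(0). \]
\item[(iii)] There is a set $Z\subset[0,\infty)$ with $|Z\cap[0,T]|=o(T)$ such that, for every $R>0$,
\[ \|(u,\partial_tu)(t)\|_{H^1\times L^2(|x|<R)}=o\big(t^{-\frac1{p+1}}\big)\qquad\text{as }t\to\infty,\ t\notin Z. \]
\end{enumerate}
\end{theorem}

The rate in (iii) is the edge of a continuum of rates that actually occur. Let $U$ be the Lane--Emden function, defined by
\begin{equation}\label{eq:LE}
U''+\tfrac2rU'+|U|^{p-1}U=0,\qquad U(0)=1,\quad U'(0)=0.
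\end{equation}

\begin{theorem}\label{thm:slow}
Let $1<p<5$ and $\epsilon>0$. Let $a\in C^1[1,\infty)$ be positive and put $\lambda:=a^{-\frac{p-1}2}$. Assume that $ta'(t)/a(t)$ is bounded, that $\lambda(t)=o(t)$, and that
\begin{equation}\label{eq:conda}
\int_1^\infty\big(t\,a(t)^{p+1}\big)^\kappa\,\frac{dt}t<\infty.
\end{equation}
Then Eq.~\eqref{eq:main} has a radial solution $u\in C^1(\R^{1+3})$, smooth if $p=3$, with $\sup_{t\in\R}\mc E(t)\le\epsilon$ and
\[ \lim_{t\to\infty}a(t)^{-1}u(t,\lambda(t)y)=U(|y|)\qquad\text{locally uniformly in }y\in\R^3. \]
In particular, for each $\sigma\in(\frac1{p+1},\frac2{p-1})$ there is a global finite-energy solution with $t^\sigma u(t,x)\to1$ for all $x\in\R^3$.
\end{theorem}

We add several comments.
\begin{itemize}
\item For $p=3$ we have $\kappa=\frac13$. All rates $t^{-\sigma}$ with $\frac14<\sigma<1$ occur, and so does $t^{-1/4}/\log t$. The rate $t^{-1/4}$ does not.
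\item A free wave $v$ of finite energy satisfies $\int\|v(t)\|_{L^2(|x|<R)}^2dt<\infty$, and Morawetz's inequality \cite{Mor68} gives the same for the defocusing equation. By Theorem \ref{thm:slow} this form of local energy decay fails for the focusing equation, for every $1<p<5$ and at arbitrarily small energy.
\item Estimate (ii) is optimal for every ratio $R/T\le1$. In (iii) the $o(\cdot)$ cannot be improved and the set $Z$ cannot be removed. See Section \ref{sec:opt}.
\item Part (i) is a weak form of soliton resolution. No localized structure survives at any velocity, and the energy is asymptotically carried by outgoing radiation. We do not prove convergence to a free wave in the energy norm. We also make no claim on the stability of the solutions in Theorem \ref{thm:slow}, or on their critical Sobolev norms.
\end{itemize}

For $p=5$, radial global solutions were classified by Duyckaerts, Kenig and Merle \cite{DKM13}, and bounded nonradial ones are resolved along a sequence of times in \cite{DJKM17}. For $3\le p<5$, radial solutions scatter if their critical Sobolev norm stays bounded \cite{She13,DodLaw15}. This hypothesis already fails for the solutions of \cite{DuyNeg}. Boundedness of global solutions goes back to Cazenave \cite{Caz85} for the Klein--Gordon equation with $p\le3$. For the cubic wave equation it is conjectured in \cite{DuyNeg} that global solutions with data in both the critical space and the energy space are bounded in $\dot H^s\times\dot H^{s-1}$ for $\frac12<s\le1$. The case $s=1$ is a step in our proof. For the defocusing equation, whose energy density is positive, results in the spirit of (i) are due to Shen \cite{She19}.

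The closest relative of Theorem \ref{thm:slow} is the construction of Donninger and Krieger \cite{DonKri13} for $p=5$, where a rescaled ground state produces a continuum of rates. Below the critical power there is no static solution of finite energy, and the nondispersive solutions in \cite{DonZen14,BurDon17,DuyNeg} are asymptotically self-similar. Self-similar profiles also underlie the supercritical results in \cite{KriSch17,SSW26}. Theorem \ref{thm:slow} shows that $U$ can act as a soliton although its energy is infinite.

Our proofs are not perturbative, and several ingredients adapt known ideas. Lemma \ref{lem:forward} is a localized form of Levine's concavity argument \cite{Lev74}. Local combinations of the energy and virial identities are central in \cite{MerZaa05,KSV14}. The energy conditions, and the domain of dependence argument in Proposition \ref{prop:avg}, come from general relativity \cite[Section 4.3]{HawEll73}. The multiplier normal to hyperboloids is used for critical equations in \cite{SteTat10,DJKM17}, and Lemma \ref{lem:mor} is of Morawetz--Pohozaev type. Exchanging the roles of $t$ and $r$ is a classical device for one-dimensional waves, see for instance \cite{Zua93}.

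\subsection{Notations}
We abbreviate $f(u)=|u|^{p-1}u$, $F(u)=\frac{|u|^{p+1}}{p+1}$, $\hat x=x/|x|$, and
\[ \alpha:=\frac{5-p}{p-1}>0,\qquad q:=3+\alpha=\frac{2(p+1)}{p-1}. \]
Thus $\frac12+\frac1{p+1}+\frac1q=1$ and $\kappa(q-1)=\alpha$. Open balls in $\R^3$ are denoted by $B_R(x_0)$, and $Q_R(t_0,x_0):=(t_0-R,t_0+R)\times B_R(x_0)$. The center is omitted when it is the origin or is clear from the context. Indices are raised and lowered with $\eta=\operatorname{diag}(-1,1,1,1)$, and repeated indices are summed. Constants implicit in $\lesssim$ and $\simeq$ depend only on $p$ unless we say otherwise.

\section{Wave equations and energy conditions}\label{sec:geo}

\subsection{Two identities}
The stress-energy tensor of Eq.~\eqref{eq:main} is
\[ T^{\mu\nu}=\partial^\mu u\,\partial^\nu u-\eta^{\mu\nu}\big(\tfrac12\partial^\sigma u\,\partial_\sigma u-F(u)\big). \]
In particular $T^{00}=\frac12|\partial u|^2-F(u)$ and $T^{0j}=-u_t\partial_ju$. Solutions satisfy
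\begin{gather}
\partial_\mu T^{\mu\nu}=0,\label{eq:cons}\\
\partial_t(uu_t)-\operatorname{div}(u\nabla u)=W:=u_t^2-|\nabla u|^2+|u|^{p+1}.\label{eq:vir}
\end{gather}

\subsection{Substitutes for positivity}
The density $T^{00}$ has no sign. Three facts compensate for this.

First, with $\theta:=\frac2{p+3}\in(\frac1{p+1},\frac12)$ we have
\begin{equation}\label{eq:coer}
T^{00}+\theta W=(\tfrac12+\theta)u_t^2+(\tfrac12-\theta)|\nabla u|^2+(\theta-\tfrac1{p+1})|u|^{p+1}\simeq e.
\end{equation}
Since $W$ is a divergence, the energy density is positive on average.

Second, the null energy condition holds pointwise. If $|\omega|=1$ and $L=(1,\omega)$, then
\begin{equation}\label{eq:nec}
T^{\mu\nu}L_\mu L_\nu=(u_t+\omega\cdot\nabla u)^2.
\end{equation}

Third, for radial $u$ the function $w=ru$ solves
\begin{equation}\label{eq:side}
w_{rr}-w_{tt}+r^{1-p}f(w)=0.
\end{equation}
With $r$ as the evolution variable this equation is \emph{defocusing}. Hence the values $u(t,0)$ can be prescribed freely.

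\subsection{The origin of the exponent}
The following count is only a heuristic. The static solution $aU(|x|/\lambda)$, with $\lambda=a^{-\frac{p-1}2}$, has energy of order $(Ta^{p+1})^\kappa$ in a ball of radius $T\gg\lambda$. By finite speed of propagation, it persists near the origin for a time $T$ if it is prepared on such a ball. The cost is bounded exactly when $a\lesssim T^{-1/(p+1)}$, and \eqref{eq:conda} says that the costs of all dyadic time intervals are summable. Theorem \ref{thm:slow} shows that the pieces can be joined without blowup. Theorem \ref{thm:decay} shows that no other configuration is cheaper.

\section{Preliminaries}

\subsection{Test functions and scaling}
For a solution, $f(u)$ is locally in $L^1_tL^2_x$ and $\partial u$ is locally in $C_tL^2_x$. Mollification and the chain rule $\partial F(u)=f(u)\partial u$ therefore give \eqref{eq:cons} and \eqref{eq:vir} in the sense of distributions. All densities are continuous in $t$ with values in $L^1_{\rm loc}$. So we may use Lipschitz test functions of compact support, with the usual boundary terms at fixed times.

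Eq.~\eqref{eq:main} is invariant under $u\mapsto R^{\frac2{p-1}}u(Rt,Rx)$. The quantities
\[ R^\alpha\int_{B_R}e\,dx\qquad\text{and}\qquad R^{\alpha-1}\iint_{Q_R}e\,dx\,dt \]
are scale invariant.

\subsection{Small data}
We use the standard energy, Strichartz and local energy decay estimates \cite{Sog08,Mor68}. If $z_{tt}-\Delta z=g$ on $I\times\R^3$ with data in $\dot H^1\times L^2$ at $t_0\in I$, then
\begin{multline}\label{eq:lin}
\|\partial z\|_{L^\infty L^2}+\|z\|_{L^\infty L^6}+\|z\|_{L^5L^{10}}
+\sup_{r>0}\big\|r^{-\frac12}|\partial z|+r^{-\frac32}|z|\big\|_{L^2(I\times B_r)}\\
\lesssim\|\partial z(t_0)\|_{L^2}+\|g\|_{L^1L^2}.
\end{multline}

\begin{lemma}\label{lem:small}
There is $m_0=m_0(p)\in(0,1)$ with the following property. Let $u$ be a solution on a compact interval $I\ni t_0$ with $|I|\le R/2$, and suppose that $m:=R^\alpha\int_{B_R(x_0)}e(t_0)\le m_0$. Then
\begin{equation}\label{eq:small1}
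\sup_{t\in I}\int_{B_{R/2}(x_0)}e(t)\lesssim\int_{B_R(x_0)}e(t_0).
\end{equation}
Moreover, there is $c\in\R$ with $|c|^{p+1}\lesssim R^{-q}m$ such that
\begin{equation}\label{eq:small2}
\frac1r\int_I\int_{B_r(x_0)}\big(|\partial u|^2+r^{-2}|u-c|^2\big)\lesssim R^{-\alpha}m,\qquad 0<r\le R/2.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $R=1$, $t_0=0$, $x_0=0$. Let $c$ be the mean of $u(0)$ over $B_1$ and $z:=u-c$. Then $|c|^{p+1}\lesssim m$, and hence $|c|^p\lesssim m^{1/2}$. By Poincar\'e's inequality, the data of $z$ extend from $B_1$ to $\R^3$ with $H^1\times L^2$ norm $\lesssim m^{1/2}$.

Let $K_s:=\{t\in I,\ |t|\le s,\ |x|<1-|t|\}$ and $Y(s):=\|z\|_{L^5L^{10}(K_s)}$. H\"older's inequality gives $\|f(u)\|_{L^1L^2(K_s)}\lesssim m^{1/2}+Y(s)^p$. On $K_s$, the function $z$ agrees with the linear wave that has the extended data and the source $1_{K_s}f(u)$. So \eqref{eq:lin} yields $Y\lesssim m^{1/2}+Y^p$. As $Y$ is continuous and $Y(0)=0$, we get $Y\lesssim m^{1/2}$ if $m_0$ is small. Both claims now follow from \eqref{eq:lin}.
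\end{proof}

\section{A priori bounds}

The aim of this section is Corollary \ref{cor:bound}, an energy inequality with no restriction on the size of the solution. We first bound time averages of $e$ and then pass to fixed times.

\subsection{Time averages}

\begin{lemma}\label{lem:forward}
There is $A=A(p)$ such that every solution on $[0,2R]$ satisfies
\[ \frac1R\int_0^R\!\!\int_{B_R(x_0)}e\lesssim\int_{B_{AR}(x_0)}e(0). \]
\end{lemma}

\begin{proof}
Let $R=1$ and $x_0=0$. For $k\ge3$ and $\epsilon\in(0,\frac12)$ set $u_0:=u(0)$, $z:=u-u_0$, and
\[ \phi:=(2-t-\epsilon|x|)_+,\qquad J:=\iint\phi^ke,\qquad m:=\int_{B_{2/\epsilon}}e(0). \]
All double integrals are over $t>0$. Testing $\partial_\mu T^{\mu0}=0$ with $\phi^{k+1}/(k+1)$ gives
\begin{equation}\label{eq:f1}
\iint\phi^kT^{00}\le\epsilon J+C_km.
\end{equation}
Testing Eq.~\eqref{eq:main} with $\phi^kz$, which vanishes at $t=0$, gives
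\[ \iint\phi^k\big(W+\nabla u\cdot\nabla u_0-f(u)u_0\big)=k\iint\phi^{k-1}z\,(u_t+\nabla\phi\cdot\nabla u). \]
An integration by parts in $t$ shows $(k-1)\iint\phi^{k-2}z^2=2\iint\phi^{k-1}zu_t$. Hence
\[ \iint\phi^{k-2}z^2\le\frac4{(k-1)^2}\iint\phi^ku_t^2. \]
Also, $|\nabla u\cdot\nabla u_0|+|f(u)u_0|\le\epsilon e+C_\epsilon e(0)$. By Cauchy--Schwarz we obtain
\begin{equation}\label{eq:f2}
\iint\phi^kW\le\frac{2k}{k-1}\iint\phi^ku_t^2+4\epsilon J+C_{k,\epsilon}m.
\end{equation}
We add $\theta$ times \eqref{eq:f2} to \eqref{eq:f1} and use \eqref{eq:coer}. The resulting coefficient of $u_t^2$ is $\frac12+\theta-\frac{2k}{k-1}\theta$, which tends to $\frac12-\theta>0$ as $k\to\infty$. Fix $k$ so that it is positive, and then fix $\epsilon$ small. This gives $J\lesssim m$. Finally, $\phi\ge\frac12$ on $[0,1]\times B_1$.
\end{proof}

\subsection{Flux through null hyperplanes}

\begin{lemma}\label{lem:null}
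Let $u$ be a solution on $[t_0-R,t_0+R]$, let $0<r\le R/2$ and $|\omega|=1$. For cylinders centered at any point $(t_0,x_0)$,
\begin{equation}\label{eq:null1}
\frac1r\iint_{Q_r}(u_t+\omega\cdot\nabla u)^2\lesssim\frac1R\iint_{Q_R}\big(|\partial u|\,|\nabla u+\omega u_t|+|u|^{p+1}\big).
\end{equation}
Consequently,
\begin{equation}\label{eq:null2}
\frac1r\iint_{Q_r}|\partial u|^2\lesssim\frac1R\iint_{Q_R}e.
\end{equation}
\end{lemma}

\begin{proof}
Let the center be the origin. The current $J^\mu:=T^{\mu\nu}L_\nu$ is divergence free. With $d:=\nabla u+\omega u_t$ we have $L^\mu\partial_\mu u=\omega\cdot d$ and $\partial^\sigma u\,\partial_\sigma u=d\cdot(\nabla u-\omega u_t)$. Therefore $|J|\lesssim|\partial u||d|+|u|^{p+1}$.

Take $0\le\zeta\in C_c^\infty(Q_R)$ with $\zeta=1$ on $Q_{R/2}$ and $|\partial\zeta|\lesssim1/R$. Let $H(s):=\max\{-1,\min\{1,\frac s{2r}\}\}$, evaluated at $s=L_\mu x^\mu=\omega\cdot x-t$. Testing with $\zeta H$ and using \eqref{eq:nec} gives
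\[ \iint\zeta H'\,(u_t+\omega\cdot\nabla u)^2=-\iint HJ^\mu\partial_\mu\zeta. \]
Since $H'=\frac1{2r}$ on $Q_r$, this proves \eqref{eq:null1}. Summing over the six unit vectors on the coordinate axes gives \eqref{eq:null2}.
\end{proof}

\begin{lemma}\label{lem:qual}
For $M>0$ and $\epsilon\in(0,1)$ there is $\Lambda=\Lambda(M,\epsilon,p)$ such that, for solutions on $[-\epsilon,\epsilon]$,
\[ \int_{-\epsilon}^\epsilon\int_{B_2}e\le M\qquad\text{implies}\qquad\int_{B_1}e(0)<\Lambda. \]
\end{lemma}

\begin{proof}
In this proof $C$ depends on $M,\epsilon,p$. Fix $x_0\in B_1$ and consider the cylinders $Q_r(0,x_0)$ with $r=2^{-n}\epsilon$, $n\ge1$. By \eqref{eq:null2}, $\iint_{Q_r}|\partial u|^2\le Cr$.

Let $c_r$ be the mean of $u$ over $Q_r$. Poincar\'e's inequality gives $\iint_{Q_r}|u-c_r|^2\le Cr^3$, and thus $|c_r-c_{r/2}|\le Cr^{-1/2}$. Since $|c_{\epsilon/2}|\le C$, summation yields $|c_r|\le Cr^{-1/2}$. So $\iint_{Q_r}(|\partial u|^2+r^{-2}u^2)\le Cr$, and there is $t_1\in(0,r/2)$ with
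\[ \int_{B_r(x_0)}\big(|\partial u|^2+r^{-2}u^2\big)(t_1)\le C. \]
By Sobolev's inequality $\|u(t_1)\|_{L^6(B_r(x_0))}\le C$. Hence $\int_{B_r(x_0)}e(t_1)\le C$, with $C$ independent of $r$. As $\alpha>0$, we can fix $r$ such that $Cr^\alpha\le m_0$. Then \eqref{eq:small1} gives $\int_{B_{r/2}(x_0)}e(0)\le C$. A covering of $B_1$ completes the proof.
\end{proof}

\subsection{A mean value inequality}
A stopping time argument turns Lemma \ref{lem:qual} into a linear estimate.

\begin{proposition}\label{prop:mv}
Every solution on $[t_0-5R,t_0+5R]$ satisfies
\[ \int_{B_R(x_0)}e(t_0)\lesssim\frac1R\iint_{Q_{5R}(t_0,x_0)}e. \]
\end{proposition}

\begin{proof}
Let $R=1$, $t_0=0$, $x_0=0$. Put $\mc I:=\iint_{Q_5}e$ and $d\mu:=1_{B_1}e(0)\,dx$, and assume $\mu\ne0$. There is $t_1\in(0,1)$ with $\int_{B_2}e(t_1)\le\mc I$. So the claim follows from \eqref{eq:small1} if $2^\alpha\mc I\le m_0$. It is therefore enough to prove
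\begin{equation}\label{eq:goal}
\mu(\R^3)\lesssim1+\mc I.
\end{equation}

\emph{Step 1: A length scale.} Let $\Lambda>0$ be a constant, to be chosen in Step 3. The function
\[ r(x):=\min\{s>0:s^\alpha\mu(B_s(x))\ge\Lambda\} \]
is positive and $1$-Lipschitz. The set $K_1:=\{r\le1\}$ is a compact, possibly empty, subset of $B_2$. As long as $K_j\ne\emptyset$, let $x_j$ minimize $r$ on $K_j$ and define
\[ r_j:=r(x_j),\qquad K_{j+1}:=\{x\in K_j:|x-x_j|\ge4r(x)\}. \]
The $r_j$ are nondecreasing and $|x_i-x_j|\ge4\max\{r_i,r_j\}$ for $i\ne j$. Hence the process stops after finitely many steps. Set
\[ \rho(x):=\min\Big\{1,\ \min_j\big(r_j+|x-x_j|\big)\Big\},\qquad\Sigma:=\sum_jr_j^{-\alpha}. \]
Then $\rho$ is positive, $1$-Lipschitz, and equal to $1$ outside $B_3$. The balls $B_{2r_j}(x_j)\subset B_4$ are disjoint, and $r_j\le\rho\le3r_j$ on $B_{2r_j}(x_j)$. Since $q=3+\alpha$,
\begin{equation}\label{eq:rho}
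\int_{B_5}\rho^{-q}\lesssim1+\Sigma.
\end{equation}

We claim that $\rho\le5r$. This is clear outside $K_1$. For $x\in K_1$, let $j$ be the last index with $x\in K_j$. Then $r_j\le r(x)$ and $|x-x_j|<4r(x)$, which proves the claim. It follows that $\mu(B_{\rho(x)/5}(x))\lesssim\Lambda\rho(x)^{-\alpha}$ for all $x$.

If $y\in B_1$ and $|x-y|<\rho(y)/6$, then $x\in B_2$, $\rho(x)\simeq\rho(y)$ and $|x-y|<\rho(x)/5$. Fubini's theorem and \eqref{eq:rho} thus give
\begin{equation}\label{eq:mu}
\mu(\R^3)\lesssim\int_{B_2}\rho(x)^{-3}\mu\big(B_{\rho(x)/5}(x)\big)dx\lesssim\Lambda(1+\Sigma).
\end{equation}

\emph{Step 2: Averaging at that scale.} Choose cutoffs $\chi\in C_c^\infty(-2,2)$ and $\zeta\in C_c^\infty(B_5)$ with values in $[0,1]$, equal to $1$ on $[-1,1]$ and on $B_4$, respectively. For $\epsilon\in(0,1)$ let
\[ \ell:=\epsilon\rho,\qquad\varphi:=\zeta(x)\chi(t/\ell(x)),\qquad\psi:=\ell^{-1}\varphi^q,\qquad J:=\iint\psi e. \]
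With $H(s):=\int_0^s\chi^q$, the Lipschitz function $\Psi:=H(t/\ell)-H(t/\epsilon)$ is supported in $[-2\epsilon,2\epsilon]\times\overline{B_3}$. It satisfies
\[ \partial_t\Psi=\psi-\epsilon^{-1}\zeta^q\chi(t/\epsilon)^q,\qquad|\nabla\Psi|\le2\epsilon\psi. \]
Testing $\partial_\mu T^{\mu0}=0$ with $\Psi$ gives
\[ \iint\psi T^{00}\le\epsilon J+\epsilon^{-1}\mc I. \]
Next, $|\partial\psi|\lesssim\ell^{-2}\varphi^{q-1}$. Young's inequality with the exponents $2$, $p+1$, $q$ yields
\[ |\partial\psi|\,|u|\,|\partial u|\le\epsilon\psi e+C_\epsilon\,\ell^{-1-q}\,1_{\{\varphi>0\}}. \]
Testing \eqref{eq:vir} with $\psi$ and using \eqref{eq:rho}, we find
\[ \iint\psi W\le\epsilon J+C_\epsilon(1+\Sigma). \]
By \eqref{eq:coer} we can fix $\epsilon=\epsilon(p)$ so small that
\begin{equation}\label{eq:Jup}
J\le C_1(1+\mc I+\Sigma).
\end{equation}
The constant $C_1$ depends only on $p$, and in particular not on $\Lambda$.

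\emph{Step 3: Choice of $\Lambda$.} Let $\Lambda:=\Lambda(6C_1,\epsilon,p)$ be given by Lemma \ref{lem:qual}. By construction, $r_j^\alpha\int_{B_{r_j}(x_j)}e(0)\ge\Lambda$. The rescaled lemma therefore implies
\[ \frac1{r_j}\int_{-\epsilon r_j}^{\epsilon r_j}\int_{B_{2r_j}(x_j)}e>6C_1r_j^{-\alpha}. \]
These cylinders are disjoint, and $\psi\ge\frac1{3r_j}$ on the $j$-th one. Thus $J\ge2C_1\Sigma$. Now \eqref{eq:Jup} gives $\Sigma\le1+\mc I$, and \eqref{eq:mu} gives \eqref{eq:goal}.
\end{proof}

Let $\Omega\subset\R^3$ be measurable. Integrating Proposition \ref{prop:mv} over $x_0\in\Omega+B_R$, we obtain
\begin{equation}\label{eq:mvset}
\int_\Omega e(t_0)\lesssim\frac1R\int_{t_0-5R}^{t_0+5R}\int_{\Omega+B_{6R}}e.
\end{equation}

\begin{corollary}\label{cor:bound}
There is $A'=A'(p)$ such that every solution on $[0,\infty)$ satisfies
\[ \int_\Omega e(t)\lesssim\int_{\Omega+B_{A't}}e(0) \]
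for all $t>0$ and all measurable $\Omega$. In particular, $\mc E(t)\lesssim\mc E(0)$.
\end{corollary}

\begin{proof}
Use \eqref{eq:mvset} with $t_0=t$ and $R=t/5$. Then apply Lemma \ref{lem:forward} with $R=2t$, integrated over $x_0$ in the same way.
\end{proof}

\section{Decay of global solutions}

Throughout this section $u$ is a global finite-energy solution.

\subsection{The solution at large scales}

\begin{proposition}\label{prop:avg}
For every $\delta>0$,
\[ \lim_{T\to\infty}\frac1T\int_0^T\!\!\int_{\R^3}\Big(|u|^{p+1}+|\nabla u+\hat xu_t|^2+1_{\{||x|-t|\ge\delta T\}}\,e\Big)dx\,dt=0. \]
\end{proposition}

\begin{proof}
It suffices to prove the claim along a subsequence of an arbitrary sequence $T_n\to\infty$.

\emph{Step 1: The limiting tensor.} To a density $g$ we associate the measures $T_n^3g(T_nt,T_nx)\,dx\,dt$ on $[0,\infty)\times\R^3$. By Corollary \ref{cor:bound} we may assume that the measures associated with $e$, $\partial^\mu u\,\partial^\nu u$ and $|u|^{p+1}$ converge weakly to $m$, $D^{\mu\nu}m$ and $Vm$. Here $D$ is a positive semidefinite matrix, $V\ge0$, and $\sum_\mu D^{\mu\mu}+V=1$ holds $m$-almost everywhere. The corollary also shows that
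\begin{equation}\label{eq:m}
m([t_1,t_2]\times\R^3)\lesssim(t_2-t_1)\mc E(0),\qquad\supp m\subset\{|x|\le A't\},
\end{equation}
and that no mass escapes to spatial infinity on bounded time intervals.

By \eqref{eq:vir}, $W=\frac12(\partial_t^2-\Delta)u^2$. For fixed $K$, H\"older's inequality gives
\[ \sup_{t\ge0}T_n^{-2}\int_{B_{KT_n}}u(t)^2\le C_K\,T_n^{\frac{p-5}{p+1}}\mc E(0)^{\frac2{p+1}}\to0. \]
So the measures associated with $W$ tend to zero in $t>0$, which means $D^\mu{}_\mu=V$. The limit of $T^{\mu\nu}$ is therefore $\Theta^{\mu\nu}m$, where
\[ \Theta^{\mu\nu}=D^{\mu\nu}-b\,\eta^{\mu\nu}V,\qquad b:=\tfrac12-\tfrac1{p+1}\in(0,\tfrac13). \]
This limit is divergence free in $t>0$.

Let $Y$ be a vector field that is $C^1$ near $\supp m$, with $\supp Y\cap\supp m$ compact. We multiply $Y$ by a cutoff in time that rises from $0$ to $1$ on $[s,2s]$, and let $s\to0$. By \eqref{eq:m},
\begin{equation}\label{eq:test}
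\Big|\int\Theta^{\mu\nu}\partial_\mu Y_\nu\,dm\Big|\lesssim\mc E(0)\,|Y(0,0)|.
\end{equation}

For a unit timelike vector $n$ we have $\Theta(n,n)=D(n,n)+bV$. In a Lorentz frame with time axis $n$, the spatial trace of $D$ equals $D(n,n)+V$. Thus $\Theta(n,n)$ controls $V$ and all entries of $D$. It follows that
\begin{equation}\label{eq:wec}
\Theta(n,n)\ge c>0\qquad m\text{-a.e.},
\end{equation}
uniformly for $n$ in a compact set of timelike vectors.

\emph{Step 2: The exterior of the light cone.} Let $|x_1|>t_1>0$, $\epsilon>0$, and
\[ \phi:=t_1-t-\sqrt{\epsilon^2+|x-x_1|^2}. \]
For $k\ge3$ the field $Y_\nu:=\partial_\nu(\phi_+^k)$ vanishes near the origin. So \eqref{eq:test} gives
\[ \int\phi_+^{k-2}\Big[(k-1)\Theta^{\mu\nu}\partial_\mu\phi\,\partial_\nu\phi+\phi\,\Theta^{\mu\nu}\partial_\mu\partial_\nu\phi\Big]dm=0. \]
The gradient of $\phi$ is timelike on the compact set $\{\phi\ge0,\ t\ge0\}$. By \eqref{eq:wec}, the bracket is positive there if $k$ is large. Hence $m(\{\phi>0\})=0$. These open sets cover $\{|x|>t\}$, so $\supp m\subset\{|x|\le t\}$.

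\emph{Step 3: The cone and its interior.} For $\epsilon\in(0,1)$ let
\[ y:=(t+\epsilon,x),\qquad\tau:=(-y^\mu y_\mu)^{1/2},\qquad n:=y/\tau. \]
On $\supp m$ we have $\epsilon^2+2\epsilon t\le\tau^2\le(t+\epsilon)^2$. Let $K\ge2$ and $\beta:=1-3b\in(0,1)$. Put $G(\tau):=\tau^\beta\chi(\tau/K)$, where $\chi$ is smooth and nonincreasing, $\chi=1$ on $[0,1]$, and $\chi=0$ on $[2,\infty)$. Then $Y:=G(\tau)n$ is admissible in \eqref{eq:test}, and $|Y(0,0)|=\epsilon^\beta$.

From $\partial_\mu\tau=-n_\mu$, $\partial_\mu n_\nu=(\eta_{\mu\nu}+n_\mu n_\nu)/\tau$ and $G'\le\beta G/\tau$ we get
\begin{align*}
\Theta^{\mu\nu}\partial_\mu Y_\nu&=-G'\big(D(n,n)+bV\big)+\frac G\tau\big(D(n,n)+(1-3b)V\big)\\
&\ge\frac G\tau\big((1-\beta)D(n,n)+\beta(1-b)V\big).
\end{align*}
Since $D(n,n)=\tau^{-2}D(y,y)$, it follows that
\[ \int_{\{t\le K-1\}}\big(D(y,y)+V\big)dm\lesssim K^{3-\beta}\epsilon^\beta\mc E(0). \]
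Let $\epsilon\to0$ and then $K\to\infty$. We find that $V=0$ and $D(y,y)=0$ hold $m$-a.e., now with $y=(t,x)$.

In $\{|x|<t\}$ the vector $y$ is timelike, so \eqref{eq:wec} shows that $m$ vanishes there. Thus $m$ is carried by $\{|x|=t>0\}$. On this set $y=tL$ with $L=(1,\hat x)$, and $D^{\mu\nu}L_\nu=0$ because $D$ is semidefinite. Finally,
\[ |\nabla u+\hat xu_t|^2=\partial^\mu u\,\partial_\mu u+2u_tL^\mu\partial_\mu u. \]
Since $m$ does not charge the axis $x=0$, the measures associated with this density converge to $(V-2D^{0\nu}L_\nu)m=0$. This proves the claim for all three terms.
\end{proof}

\subsection{A Morawetz estimate}
For the focusing sign, the classical multiplier $\partial_r+\frac1r$ produces a negative potential term. The growth $r^{1-\kappa}$ in the next proof exactly removes it.

\begin{lemma}\label{lem:mor}
Let $0<R\le R'$ and let $I\subset[0,\infty)$ be an interval with $|I|\le4R'$. Then
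\[ \frac1{R'}\int_I\int_{B_R}e\lesssim\Big(\frac R{R'}\Big)^\kappa\sup_{t\in I}\int_{B_{2R'}}\Big(e+\frac{u^2}{|x|^2}\Big)dx. \]
\end{lemma}

\begin{proof}
By scaling, let $R=1$. Denote the supremum by $M$ and put $s:=1+|x|$. Let $\zeta\in C_c^\infty(B_2)$ be a fixed cutoff equal to $1$ on $B_1$, and define
\[ X:=\zeta(x/R')\,s^{-\kappa}x,\qquad g:=\tfrac{1+\kappa}2\,\zeta(x/R')\,s^{-\kappa}. \]
The function $P(t):=\int u_t(X\cdot\nabla u+gu)\,dx$ satisfies $|P|\lesssim(R')^{1-\kappa}M$ on $I$. By \eqref{eq:cons} and \eqref{eq:vir},
\[ -P'=\int\Big(T^{ij}\partial_iX_j-gW-\tfrac12u^2\Delta g\Big)dx. \]
The annulus $R'\le|x|\le2R'$ contributes $O((R')^{-\kappa}M)$.

In $B_{R'}$ we have
\[ \partial_iX_j=s^{-\kappa}\big(\delta_{ij}-\kappa(1-\tfrac1s)\hat x_i\hat x_j\big),\qquad\operatorname{div}X=s^{-\kappa}\big(3-\kappa+\tfrac\kappa s\big). \]
The definition of $\kappa$ is equivalent to $\frac{3-\kappa}{p+1}=\frac{1+\kappa}2$. Hence, with $u_r=\hat x\cdot\nabla u$,
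\begin{multline*}
s^\kappa\big(T^{ij}\partial_iX_j-gW\big)=\Big(1-\kappa+\frac\kappa{2s}\Big)u_t^2+\frac\kappa{2s}u_r^2\\
+\Big(\kappa-\frac\kappa{2s}\Big)\big(|\nabla u|^2-u_r^2\big)+\frac\kappa sF(u)\ \ge\ \frac{\kappa\,e}{(p+1)s}.
\end{multline*}
Moreover, $\Delta s^{-\kappa}=\kappa s^{-\kappa-2}(\kappa+1-2s/|x|)\le0$. Integration over $I$ gives $\int_I\int_{B_1}e\lesssim(R')^{1-\kappa}M$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:decay}}
The bound on $\mc E$ is contained in Corollary \ref{cor:bound}.

\emph{Part (i).} The third limit is part of Proposition \ref{prop:avg}. For the second, let $\delta\le1$ and use \eqref{eq:mvset} with $\Omega=\{||x|-t_0|\ge\delta t_0\}$ and $R=\delta t_0/20$. The domain of integration on the right lies in $\{0\le t\le2t_0,\ ||x|-t|\ge\frac9{20}\delta t_0\}$. So the right-hand side tends to zero as $t_0\to\infty$, by Proposition \ref{prop:avg}.

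For the first limit we show that
\begin{equation}\label{eq:vanish}
\sup_{x_0\in\R^3}\|u(t)\|_{L^{p+1}(B_1(x_0))}\to0.
\end{equation}
Suppose that this fails along $t_n\to\infty$, with centers $x_n$. By the second limit we may assume $x_n/t_n\to\omega$ with $|\omega|=1$. By the bound on $\mc E$, a subsequence of $u(t_n+\cdot,x_n+\cdot)$ converges weakly in $H^1_{\rm loc}(\R^{1+3})$ and strongly in $C_{\rm loc}(\R,L^{p+1}_{\rm loc})$. The limit $v$ solves Eq.~\eqref{eq:main} in distributions. The function $v_0:=v(0)$ is nonzero, with $v_0\in L^{p+1}$ and $\nabla v_0\in L^2$.

Fix $r>0$ and $\delta\in(0,\frac14)$, and apply \eqref{eq:null1} at $(t_n,x_n)$ with $R=\delta t_n$. For large $n$ we have, on the large cylinder,
\[ |\nabla u+\omega u_t|\le|\nabla u+\hat xu_t|+C\delta|u_t|. \]
Proposition \ref{prop:avg} and Cauchy--Schwarz therefore give
\[ \frac1r\iint_{Q_r}(v_t+\omega\cdot\nabla v)^2\lesssim\delta\,\mc E(0). \]
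As $\delta$ and $r$ are arbitrary, $v(t,x)=v_0(x-t\omega)$. After a rotation $\omega=(0,0,1)$, and the equation becomes $-(\partial_1^2+\partial_2^2)v_0=f(v_0)$.

For almost every $x_3$, the slice $\varphi=v_0(\cdot,x_3)$ is a weak solution of $-\Delta\varphi=f(\varphi)$ on $\R^2$ with $|\nabla\varphi|^2+F(\varphi)\in L^1$. It is $C^2$ by elliptic regularity. Pohozaev's identity in two dimensions gives
\[ 2\int_{|x'|<s}F(\varphi)\le s\int_{|x'|=s}\big(F(\varphi)+\tfrac12|\nabla\varphi|^2\big). \]
The right-hand side tends to zero along a sequence $s\to\infty$. So $\varphi=0$, and hence $v_0=0$. This contradiction proves \eqref{eq:vanish}.

Now tile $\R^3$ by unit cubes $K$. Interpolating \eqref{eq:vanish} with the $L^6$ bound gives $\sup_K\|u(t)\|_{L^\nu(K)}\to0$. The sum $\sum_K\|u(t)\|_{L^\nu(K)}^{p+1}$ is bounded, because $\|u\|_{L^\nu(K)}\lesssim\|\nabla u\|_{L^2(K)}+\|u\|_{L^{p+1}(K)}$ and $p+1>2$. Since $\nu>p+1$, we conclude that $\|u(t)\|_{L^\nu}\to0$.

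\emph{Part (ii).} For $R\ge T$ this follows from the bound on $\mc E$. For $R<T$, translate $x_0$ to the origin and use Lemma \ref{lem:mor} with $R'=T$, together with Hardy's inequality.

\emph{Part (iii).} The Hardy inequality on a ball and the bound $T^{-2}u^2\le|u|^{p+1}+T^{-q}$ give
\[ \int_{B_{T/2}}\frac{u^2}{|x|^2}\lesssim\int_{B_{T/2}}\big(|\nabla u|^2+T^{-2}u^2\big)\lesssim\int_{B_{T/2}}e+T^{-\alpha}. \]
By (i), this tends to zero uniformly for $t\in[T,2T]$. Let $\lambda:=T^{1/q}$, so that $(\lambda/T)^\kappa=\lambda^{-\alpha}$. Lemma \ref{lem:mor} with $R=\lambda$ and $R'=T/4$ provides numbers $\epsilon_T>0$ with
\[ \frac1T\int_T^{2T}\Big(\lambda^\alpha\int_{B_\lambda}e\,dx\Big)dt\le\epsilon_T,\qquad\epsilon_T\to0. \]
Thus, at the scale $\lambda$, the solution is small most of the time.

Divide $[T,2T]$ into intervals of equal length between $\lambda/4$ and $\lambda/2$. All but a fraction at most $\epsilon_T^{1/2}$ of them contain a time at which $\lambda^\alpha\int_{B_\lambda}e\le\epsilon_T^{1/2}$. Fix $R>0$ and let $T$ be large. On each such interval $I$, estimate \eqref{eq:small2} yields
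\[ \frac1{|I|}\int_I\int_{B_R}\big(|\partial u|^2+u^2\big)\le C_R\Big(\lambda^{-1-\alpha}\epsilon_T^{\frac12}+\lambda^{-\frac{2q}{p+1}}\epsilon_T^{\frac1{p+1}}\Big). \]
Both powers of $\lambda$ equal $T^{-\frac2{p+1}}$. By Chebyshev's inequality, for each integer $n\ge1$ the set
\[ Z_{n,j}:=\Big\{t\in[2^j,2^{j+1}]:\ t^{\frac1{p+1}}\|(u,u_t)(t)\|_{H^1\times L^2(B_n)}>\tfrac1n\Big\} \]
has measure $o(2^j)$ as $j\to\infty$. Choose $j_1<j_2<\cdots$ with $|Z_{n,j}|\le2^j/n$ for $j\ge j_n$. The union $Z$ of all $Z_{n,j}$ with $j_n\le j<j_{n+1}$ has the required properties. \qed

\section{Slowly decaying solutions}

\subsection{Evolution from the axis}
For a radial solution and $w=ru$ we define
\[ S:=\tfrac12(w_t^2+w_r^2)+r^{1-p}F(w). \]
Eq.~\eqref{eq:side} implies
\begin{equation}\label{eq:S}
\partial_rS-\partial_t(w_tw_r)=-(p-1)r^{-p}F(w)\le0,\qquad|w_tw_r|\le S.
\end{equation}

\begin{lemma}\label{lem:axis}
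For every $h\in C^\infty(\R)$, Eq.~\eqref{eq:main} has a radial solution $u_h\in C^1(\R^{1+3})$ with $u_h(t,0)=h(t)$ and $ru_h\in C^2(\R\times[0,\infty))$. It is smooth if $p=3$. Furthermore, let $a>0$ be a constant and $\lambda=a^{-\frac{p-1}2}$.
\begin{enumerate}
\item[(a)] If $h=a$ for $|t-t_0|\le K$, then $u_h=aU(r/\lambda)$ for $|t-t_0|+r\le K$.
\item[(b)] For each $K>0$ there are $\delta_K,C_K>0$ such that, if $|h-a|\le\delta a$ for $|t-t_0|\le K\lambda$ and $\delta\le\delta_K$, then $|u_h(t_0,r)-aU(r/\lambda)|\le C_K\delta a$ for $r\le K\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
By d'Alembert's formula, Eq.~\eqref{eq:side} with $w(t,0)=0$ and $w_r(t,0)=h(t)$ takes the form
\begin{equation}\label{eq:volt}
u(t,r)=\frac1{2r}\int_{t-r}^{t+r}h(t')\,dt'-\frac1{2r}\int_0^r\!\!\int_{t-r+s}^{t+r-s}s\,f(u(t',s))\,dt'ds.
\end{equation}
The last term is bounded by $\int_0^rs\sup_{t'}|f(u(t',s))|\,ds$, and similarly for differences. So \eqref{eq:volt} is a Volterra equation in $r$. On each trapezoid $\{|t|+r\le K,\ 0\le r\le K-1\}$ it has a unique continuous solution for small $r$, which continues as long as it stays bounded.

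Since $f\in C^1$, we can differentiate \eqref{eq:volt} in $t$ and find that $u_t$ exists and is continuous. The formula then shows that $w=ru$ is $C^2$. Hence $u(t,r)=\int_0^1w_r(t,sr)\,ds$ is $C^1$, with $u_r(t,0)=\frac12w_{rr}(t,0)=0$.

We have $S(t,0)=\frac12h(t)^2$, so \eqref{eq:S} gives
\[ \int_{|t|\le K-r}S(t,r)\,dt\le\frac12\int_{-K}^Kh^2. \]
For $r$ bounded away from zero, this controls $w_t(\cdot,r)$ in $L^2$ and $w(\cdot,r)$ in $L^{p+1}$, on an interval of length at least $2$. Thus $u$ stays bounded, and it exists for all $(t,r)$.

The function $u(t,|x|)$ is $C^1$ and solves Eq.~\eqref{eq:main} classically off the axis. It is therefore a distributional solution on $\R^{1+3}$. If $p=3$, we can differentiate \eqref{eq:volt} in $t$ any number of times. Elliptic regularity for $\Delta u=u_{tt}-u^3$ and its time derivatives then gives smoothness.

For $h\equiv a$ the solution is $aU(r/\lambda)$, so (a) follows from uniqueness. For (b) we scale to $a=1$ and let $d(r):=\sup_{|t-t_0|\le K-r}|u(t,r)-U(r)|$. As long as $d\le1$, Eq.~\eqref{eq:volt} gives $d(r)\le\delta+C_K\int_0^rd(s)\,ds$. Gronwall's inequality concludes the proof.
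\end{proof}

\subsection{The energy of the static solution}
The next bound is classical \cite{Fow31}. We include a short proof.

\begin{lemma}\label{lem:LE}
Let $S_a(r)$ be the density $S$ of $aU(r/\lambda)$, where $\lambda=a^{-\frac{p-1}2}$. Then
\[ \int_0^KS_a(r)\,dr\lesssim(Ka^{p+1})^\kappa\qquad\text{for all }a,K>0. \]
\end{lemma}

\begin{proof}
Let $w=rU$ and $\gamma:=1-\kappa=\frac{2(p-1)}{p+3}$. Define
\[ y:=r^\gamma S_1,\qquad P:=y-\tfrac\gamma2r^{\gamma-1}ww'. \]
We have $S_1'=-(p-1)r^{-p}F(w)$ and $(ww')'=w'^2-(p+1)r^{1-p}F(w)$. By the choice of $\gamma$,
\[ P'=\tfrac{\gamma\kappa}2\,r^{\gamma-2}ww'. \]
Since $p-1-\gamma=\frac\gamma2(p+1)$, we have $|w|\lesssim r^{\gamma/2}y^{1/(p+1)}$ and $|w'|\lesssim r^{-\gamma/2}y^{1/2}$. Thus $|ww'|\lesssim1+y$, and
\[ |P-y|\lesssim r^{-\kappa}(1+y),\qquad|P'|\lesssim r^{-1-\kappa}(1+y). \]
For large $r$ this gives $1+P\simeq1+y$, and Gronwall's inequality shows that $y$ is bounded. As $S_1\le S_1(0)=\frac12$, we get $S_1(r)\lesssim r^{\kappa-1}$ for all $r>0$. The claim follows from $S_a(r)=a^2S_1(r/\lambda)$ and $a^2\lambda^{1-\kappa}=a^{(p+1)\kappa}$.
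\end{proof}

\subsection{Joining static pieces}
We now take $h$ to be constant on long intervals. The solution is then exactly static on large double cones. Outside these cones we need only the inequality \eqref{eq:S}, so no stability property of $U$ is required.

\begin{proposition}\label{prop:glue}
Let $h\in C^\infty(\R)$, and let $(I_k)$ be a locally finite family of disjoint bounded open intervals with $h=a_k>0$ on $I_k$. Suppose that
\[ \mc N:=\int_{\R\setminus\bigcup_kI_k}h^2\,dt+\sum_k\big(|I_k|\,a_k^{p+1}\big)^\kappa<\infty. \]
Then $u_h$ satisfies $\sup_{t\in\R}\mc E(t)\lesssim\mc N$.
\end{proposition}

\begin{proof}
Let $t_k$ be the midpoint of $I_k$, and let
\[ \Delta_k:=\{(t,r):r\ge0,\ |t-t_k|+r<|I_k|/2\}. \]
These triangles are disjoint. On $\overline{\Delta_k}$ we have $w_t=0$ and $S=S_{a_k}$, by Lemma \ref{lem:axis}(a). Denote by $\mc O$ the complement of their union in $\R\times[0,\infty)$.

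Fix $r_0>0$ and integrate \eqref{eq:S} over $\mc O\cap\{|t|+r\le K,\ r\le r_0\}$. The flux through the outer sides $|t|+r=K$ has the favorable sign. Each of the two slanted sides of $\Delta_k$ contributes at most $\int_0^{|I_k|/2}S_{a_k}\,dr$. Letting $K\to\infty$ and using Lemma \ref{lem:LE}, we obtain
\[ \int_{\{t:(t,r_0)\in\mc O\}}S(t,r_0)\,dt\le\frac12\int_{\R\setminus\bigcup_kI_k}h^2+2\sum_k\int_0^{|I_k|/2}S_{a_k}\,dr\lesssim\mc N. \]
On the other hand, a line of constant $t$ meets at most one triangle. Hence $\int_{\{r:(t,r)\notin\mc O\}}S\,dr\lesssim\mc N$ for each $t$. The two bounds together give
\[ \int_{t_0-R}^{t_0+R}\int_0^RS\,dr\,dt\lesssim R\,\mc N\qquad\text{for all }t_0\in\R,\ R>0. \]
Now $r^2e=w_t^2+(w_r-w/r)^2+r^{1-p}|w|^{p+1}$, and $\int_0^Rw^2r^{-2}dr\le4\int_0^Rw_r^2\,dr$ by Hardy's inequality. Therefore $\frac1R\iint_{Q_R(t_0,0)}e\lesssim\mc N$. We apply Proposition \ref{prop:mv} and let $R\to\infty$.
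\end{proof}

These solutions are also continuous in time with values in $(\dot H^1\cap L^{p+1})\times L^2$. Indeed, \eqref{eq:small1} applies on all balls of a fixed small radius. Summing over distant balls shows that the spatial tails of $e$ are small, locally uniformly in time.

\subsection{Proof of Theorem \ref{thm:slow}}
Here constants may depend on the function $a$. Since $ta'/a$ is bounded, $a(t)\simeq a(2^j)$ on $[2^j,2^{j+1}]$. So \eqref{eq:conda} says that the numbers
\[ \epsilon_j:=\big(2^ja(2^j)^{p+1}\big)^\kappa \]
are summable. Choose positive integers $n_j\to\infty$ with $\sum_jn_j\epsilon_j<\infty$.

For $j\ge j_0$, divide $[2^j,2^{j+1})$ into $n_j$ intervals of equal length. Consider the step function that vanishes for $t<2^{j_0}$ and, on each of these intervals, equals the value of $a$ at the left endpoint. We obtain $h\in C^\infty(\R)$ by replacing each jump with a smooth monotone transition on a short interval. We make these intervals so short that the integral of $h^2$ over their union is at most $2^{-j_0}$. Then
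\[ \mc N\lesssim2^{-j_0}+\sum_{j\ge j_0}n_j\epsilon_j. \]
By Proposition \ref{prop:glue}, the solution $u:=u_h$ has $\sup_t\mc E(t)\le\epsilon$ if $j_0$ is large.

Since $n_j\to\infty$ and $ta'/a$ is bounded, $h(t)/a(t)\to1$. As $\lambda(t)=o(t)$, it follows that for each fixed $K$,
\[ \sup_{|t'-t|\le K\lambda(t)}\Big|\frac{h(t')}{a(t)}-1\Big|\to0\qquad(t\to\infty). \]
Lemma \ref{lem:axis}(b) now gives $a(t)^{-1}u(t,\lambda(t)y)\to U(|y|)$, uniformly for $|y|\le K$.

For $a(t)=t^{-\sigma}$, the hypotheses amount to $\frac1{p+1}<\sigma<\frac2{p-1}$. In this case $\lambda(t)\to\infty$, and $U(0)=1$ gives $t^\sigma u(t,x)\to1$ for every $x$. \qed

\subsection{Optimality of Theorem \ref{thm:decay}}\label{sec:opt}
Eq.~\eqref{eq:LE} gives $|U|\le1$ and $U(r)\ge1-r^2/6$. In each of the following examples we apply Proposition \ref{prop:glue}. Outside the given intervals, $h$ drops to zero so quickly that the first term of $\mc N$ is at most $1$.

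For $T\ge1$ let $h=1$ on $(-1,T+1)$. Then $\mc E(0)\lesssim T^\kappa$ and $u_h=U$ on $[0,T]\times B_1$. So the two sides of (ii) are comparable for $R=1$ and every $T\ge1$.

Next, let $\delta(t)\to0$ be any positive function. Choose $T_k\ge10$ with $T_{k+1}\ge10T_k$ and $\delta(t)\le2^{-k}$ for $t\ge T_k$. With $I_k=(T_k/2,3T_k)$ and $a_k=2^{-k}T_k^{-1/(p+1)}$ we get a global finite-energy solution such that
\[ \|u(t)\|_{L^2(B_1)}\ge\delta(t)\,t^{-\frac1{p+1}}\qquad\text{for }t\in\bigcup_k[T_k,2T_k]. \]
This set has positive upper density, so the $o(\cdot)$ in (iii) cannot be quantified.

Finally, with $I_k=(T_k-2,T_k+2)$ and $a_k=2^{-k}$ we get a global finite-energy solution with $\|u(T_k)\|_{L^2(B_1)}\ge\delta(T_k)$. So no rate of decay holds without an exceptional set of times.

\end{document}
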